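\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Periods of K3 atoms]{Periods of K3 atoms \\ and birational types of fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ci}{\mathrm{i}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\tY}{{\widetilde{Y}}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bK}{\overline{\mathcal{K}}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\re}{Re}

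\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nt}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\begin{abstract}
Gu\'er\'e proved that a rational cubic, Gushel--Mukai, or Verra fourfold has the transcendental lattice of a K3 surface.
We attach to a K3 atom a period in an orthogonal modular variety and show that birational maps can only move it along rational curves.
It follows that, outside finitely many Noether--Lefschetz divisors, the integral vanishing cohomology is a complete birational invariant of cubic and Gushel--Mukai fourfolds.
In particular, a cubic outside these divisors is birational to no other smooth cubic.
We also prove the converse of Gu\'er\'e's theorem for all smooth Verra fourfolds, which determines the rational ones.
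\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
The atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY} turn Iritani's blow-up formula \cite{Iritani} into birational invariants, and show that a very general cubic fourfold is irrational.
Gu\'er\'e \cite{JG} derived from them a condition on the $\QQ$-Hodge structure of a rational cubic.
It was extended to Gushel--Mukai (GM) and Verra fourfolds in \cite{BMP,BGMP} and applied to special fourfolds in \cite{Fay}.
OpenAI \cite{OpenAI} then used an invariant of the integral transcendental lattice $T_X$ to treat very general members of Hassett divisors of large discriminant.

Our starting point is the main theorem of \cite{Guere}: if a smooth cubic, GM, or Verra fourfold $X$ is rational, then there is a Hodge isometry
\begin{equation}\label{K3}
T_X \simeq T_\Sigma(-1) \quad \textrm{for some projective K3 surface $\Sigma$.}
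\end{equation}
Here the twist also reverses the sign of the form.
(The statement in \cite{Guere} is written for the full lattices, whose discriminants differ; its proof gives \eqref{K3}.)
Pairs of birational cubics are compared by the same method in \cite{JS}.

Two questions remain: what is a complete birational invariant, and is \eqref{K3} sufficient for rationality?
Write $P_X \subset H^4(X,\ZZ)$ for the vanishing cohomology.
A cubic or GM fourfold is \textit{special of discriminant $d$} if $P_X$ contains a non-zero Hodge class whose orthogonal complement in $P_X$ has discriminant $d$.
This is a divisorial condition \cite{Hassett,DIM}.
We call $d$ \textit{isotropic} if it has the form $2(a^2+ab+b^2)$ in the cubic case, or $a^2+b^2$ in the GM case.

\begin{thm*}[see Theorem \ref{main}]
There is an effectively computable integer $D$ with the following properties.
Let $X$ be a smooth cubic or GM fourfold.
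\begin{enumerate}
\item Assume that $X$ is not special of any discriminant $d \leq D$.
Then a smooth cubic or GM fourfold $X'$ is birational to $X$ if and only if $P_{X'}$ is Hodge isometric to $P_X$.
When $X$ is a cubic, this means $X' \simeq X$.
\item Assume only that $X$ is not special of any isotropic discriminant $d \leq D$.
Then the cubic and GM fourfolds $X'$ birational to $X$ give at most $D$ Hodge isometry classes $P_{X'}$.
Moreover, $X$ is not birational to a fourfold with $h^{3,1}=0$, hence is irrational.
\end{enumerate}
\end{thm*}

Both hypotheses are Zariski open.
The lattice $T_X$ alone cannot give such statements: the fourfolds satisfying \eqref{K3} are Zariski dense, and so are the cubics sharing their transcendental lattice with another cubic \cite{FanLai}.
The third family behaves in the opposite way.

\begin{thm*}[see Theorem \ref{verra}]
A smooth Verra fourfold is rational if and only if it satisfies \eqref{K3}.
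\end{thm*}

For the first theorem, we show that the K3 atom carries a Mukai lattice and a period in the algebraic part of this lattice.
The period recovers $P_X$.
This requires an analytic form of the blow-up formula, of the kind predicted in the introduction of \cite{Iritani}.
The Mellin--Barnes computation behind it is close to that of Shen--Shoemaker \cite{ShSh}.
To keep the period inside its period domain we use $tt^*$-geometry \cite{HS,Itt,Mochizuki}.
A weak factorization then yields a chain of rational curves in a modular variety.
We control these curves by comparing their degree with their number of cusps and elliptic points, as Bakker--Tsimerman do in \cite{BT}; our comparison uses Kudla's Green function \cite{Kudla}.

The proof of the second theorem is independent of the first.
It rests on van Geemen's description of Brauer classes on double planes \cite{vG} and on specialization of rationality \cite{KT}.
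The closest work is that of Singh \cite{Singh}, who combines \cite{Guere} with quadric surface bundles to study cubics containing a plane.

We do not compute $D$, we do not decide which members of the excluded divisors are rational, and we say nothing about stable rationality.

\section{The quantum connection}
Varieties are smooth, projective and connected over $\CC$.
The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Quantum cohomology}
Let $Y$ be a variety of dimension $n$.
We write $H_Y=H^{\mathrm{even}}(Y,\CC)$, and $A_Y \subset H_Y$ for the complex span of the rational Hodge classes.
Let $(\cdot,\cdot)$ be the Poincar\'e pairing and $\mu=(\deg-n)/2$.
For $\tau=\sum \tau_{2k} \in A_Y$, let $\kappa_\tau$ be the quantum product by $c_1(Y)+\sum(1-k)\tau_{2k}$.
The quantum connection on $H_Y$ is
$$\nabla_a=\partial_a+z^{-1}a\star_\tau \quad (a \in A_Y), \qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\kappa_\tau+\mu.$$
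It commutes with the Hodge group, so it preserves $A_Y$ and $A_Y^\perp$.

Choose ample integral classes $h_i$ forming a basis of $\NS(Y)_\QQ$, and write the Novikov monomials as $x^\beta=\prod x_i^{h_i\cdot\beta}$.
We call $Y$ \textit{convergent} if the operators $a\star_\tau$ converge near $(x,\tau)=(0,0)$.

\begin{rem}\label{bernstein}
By the string, divisor, and dimension equations, a coefficient of degree $k$ in $x$ is a polynomial of degree $O(k+1)$ in the coordinates of $\tau_4,\tau_6,\dotsc$ and in the exponentials of the coordinates of $\pm\tau_2$.
If such polynomials are $O(C^k)$ on one open set, their coefficients satisfy a bound of the same form.
Thus convergence means that the invariants of class $\beta$, divided by the usual factorials, are at most $C^{1+h\cdot\beta}$ for $h$ ample.
It can be tested near any point $(0,\tau)$ and with any non-empty family of ample classes, and it then holds near all these points.
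\end{rem}

\begin{dfn}
A \textit{large radius sequence} is a sequence $\tau_k-t_k\omega_k+\ci b_k$ in $A_Y$, with $\tau_k$ bounded, $\omega_k$ in a compact subset of the ample cone, $t_k\to+\infty$, and $b_k\in\NS(Y)_\RR$.
A \textit{large radius domain} is a connected open subset of $A_Y$, stable under $\ci\NS(Y)_\RR$, containing almost all terms of every such sequence.
\end{dfn}

By exhaustion, a property that holds for almost all terms of every such sequence holds on a large radius domain.
If $Y$ is convergent, we set $x=1$, and the divisor equation makes $\nabla$ holomorphic on such a domain $B$.
Let $B^\circ\subset B$ be the set where $\kappa_\tau$ has the maximal number of distinct eigenvalues.
Its complement is a proper analytic subset.

\subsection{Integral atoms}
Let $\Lambda_Y$ be the topological group $K^0(Y)$ modulo torsion, with its unimodular Euler form $\chi$.
The Chern character gives it a Hodge structure of weight zero.
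Put $\Ch=(2\pi\ci)^{\deg/2}\ch$, and let $L=\id+O(z^{-1})$ be the standard fundamental solution, whose classical part is $e^{-\tau/z}$.
By \cite{Iint}, the sections
$$s_\xi=(2\pi)^{-n/2}L(\tau,z)z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(\xi),\qquad \xi\in\Lambda_Y,$$
are flat and satisfy $(s_\xi(e^{-\pi\ci}z),s_\eta(z))=\chi(\xi,\eta)$.
They form a lattice, which is invariant under the monodromy in $z$ and under translation of $\tau$ by $2\pi\ci\NS(Y)$.
For $\rho>0$, homogeneity gives
\begin{equation}\label{flow}
\rho^\mu s_\xi(\tau,\rho z)=s_\xi(\tau^\rho,z),\qquad \tau^\rho:=\sum\rho^{k-1}\tau_{2k}-c_1(Y)\log\rho.
\end{equation}

The module $H_Y[[z]]$ splits, compatibly with $\nabla$, into blocks indexed by the eigenvalues $u$ of $\kappa_\tau$.
We call $\tau$ \textit{regular} if each block has a regular singularity once its solutions are multiplied by $e^{u/z}$.
A direction $\theta$ is \textit{admissible} if $e^{\ci\theta}\RR$ contains no difference of distinct eigenvalues.
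We denote by $S_\theta$ a sector with bisector $\theta$ and opening slightly larger than $\pi$.
We use the following standard facts on Stokes data at a regular $\tau$, see \cite{SabbahBook,GGI,SaSh}.
\begin{itemize}
\item[(S1)] For $\theta$ admissible, each formal solution of a block is the asymptotic expansion on $S_\theta$ of a unique flat section.
This gives a decomposition $\Lambda_Y\otimes\CC=\bigoplus V_u^\theta$, semi-orthogonal for $\chi$.
The space $V_u^\theta$ consists of the sections $s$ such that $e^{u/z}s$ has moderate growth on $S_\theta$, and $\chi$ restricts there to the pairing of formal solutions.
\item[(S2)] When $\theta$ crosses a direction $\theta_0$, the space $V_u^\theta$ is mutated through the sum of the $V_{u'}^\theta$ with $u'\in u+e^{\ci\theta_0}\RR_{>0}$.
The mutation preserves the associated formal solutions.
\item[(S3)] Regularity is a closed analytic condition on $B^\circ$.
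If it holds on all of $B^\circ$, the formal solutions form local systems, and $V_u^\theta$ is locally constant in $(\tau,\theta)$ as long as $\theta$ is admissible.
\end{itemize}

\begin{dfn}
A regular $\tau$ is \textit{integral} if $\Lambda_Y$ is the direct sum of the lattices $\Lambda_u:=\Lambda_Y\cap V_u^\theta$.
We call these sub-Hodge structures the \textit{atoms} at $\tau$, and view them as lattices of formal solutions.
\end{dfn}

Atoms are unimodular, and mutations through unimodular lattices are integral.
So neither integrality nor the atoms depend on $\theta$.
If $B^\circ$ is regular and has one integral point, then all its points are integral.

\subsection{Positivity}
The sections $s_\xi$ with $\xi$ a Hodge class span a real form of the trivial bundle $A_Y$ over $\CC^*$.

\begin{dfn}
The parameter $\tau$ is \textit{positive at radius $\rho$} if $A_Y$ has a frame $f$, holomorphic on $|z|<\rho$ and continuous on $|z|\leq\rho$, which is real on $|z|=\rho$ and satisfies $(f_i(-z),f_j(z))=\delta_{ij}$.
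\end{dfn}

In the terminology of \cite{HS}, the rescaled TERP structure is pure and polarized.
A positive frame extends to $\CC$ by reflection.
It is an $\RR$-basis of the holomorphic sections that are real on the circle, so it is unique up to a real orthogonal matrix.
An orthogonal sum is positive if and only if its summands are, and positivity is stable under tensor products.

\begin{lem}\label{stab}
Rescale the disc to $|v|\leq1$.
Let $\Phi$ be a smooth frame, real on the circle, with $\|\Phi^{-1}\bar\partial\Phi\|\leq\epsilon$.
Assume that the matrix $(\Phi_i(-v),\Phi_j(v))$ is within $\epsilon$ of the identity at one point of the circle.
If $\epsilon$ is small in terms of the rank, there is a positive frame $\Phi g$ with $\|g-\id\|\leq C\epsilon$.
\end{lem}

\begin{proof}
Adding to the Cauchy transform its reflection in the circle gives a right inverse $L^\infty\to C^0$ of $\bar\partial$ with real boundary values.
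By contraction, we solve $\bar\partial g=-(\Phi^{-1}\bar\partial\Phi)g$ with $g$ close to $\id$ and real on the circle.
The Gram matrix of $\Phi g$ is holomorphic and real on the circle, hence constant and symmetric.
It is close to $\id$, so we can orthonormalize.
\end{proof}

In particular, positivity is open, and positive frames can be chosen smoothly in parameters.
Consider a holomorphic map $w\mapsto(\tau(w),\zeta(w))$ on a connected open subset of $\CC$.
We call it \textit{positive} if $\tau(w)$ is positive at radius $|e^{-\zeta(w)}|$ for all $w$.
Put $z=e^{-\zeta}v$.
In positive frames, the connection at fixed $v$ is real for $|v|=1$, and its only pole at $v=0$ is a simple pole of its $(1,0)$-part.
Hence it reads
\begin{equation}\label{tt}
d+\alpha+v^{-1}\Theta\,dw+v\,\overline{\Theta}\,d\bar w,
\end{equation}
where $\alpha$ is real and skew, and $\Theta$ is symmetric and conjugate to $e^\zeta(\tau'\star+\,\zeta'\kappa)$.
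Along a path, we may choose the frames so that $\alpha=0$.
Flatness for all $v$ says that $\Theta\,dw$ is the Higgs field of a harmonic bundle.
Simpson's estimate \cite[Proposition 2.1]{Moch2} therefore gives
\begin{equation}\label{simpson}
\|\Theta(w)\|\leq C\Big(\delta^{-1}+\sup_{|w'-w|<\delta}\max|\mathrm{Sp}\,\Theta(w')|\Big)
\end{equation}
if the map is positive on the disc $|w'-w|<\delta$.
Here $C$ depends only on the rank.

\begin{lem}\label{propag}
\begin{enumerate}
\item A locally uniform limit of positive maps, with values in $B\times\CC$, is positive as soon as it is positive at one point.
\item Assume that all $\tau\in B$ are positive at radius $1$.
If a non-pluripolar set of $\tau\in B$ is positive at all radii $\rho\leq1$, then so is every $\tau\in B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) At the given point, the frames converge by Lemma \ref{stab}.
Transport them along a path with $\alpha=0$.
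By \eqref{tt} and \eqref{simpson}, they stay bounded on $|v|=2$, hence on $|v|\leq2$.
At the end of the path, a subsequence converges to a positive frame.

(2) Let $R(\tau)\in(0,\infty]$ be the supremum of the $t$ such that $\tau$ is positive at all radii in $[e^{-t},1]$.
It is lower semicontinuous.
Take a closed analytic disc $\tau(w)$ in $B$ and a polynomial $\phi$ with $0\leq\re\phi<R$ on its boundary.
The set of $s\in[0,1]$ for which $(\tau(w),s\phi(w))$ is positive contains $0$, is open, and is closed by (1).
So $\re\phi<R$ on the whole disc.
Thus $-R$ is plurisubharmonic or identically $-\infty$, and the hypothesis forces the second case.
\end{proof}

The next lemma is due to Iritani \cite[Theorem 3.9]{Itt}; we shall need its proof.

\begin{lem}\label{lrl}
Let $Y$ be convergent.
Along a large radius sequence, and for radii in a compact subset of $\RR_{>0}$, almost all terms are positive.
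Their positive frames $f$ are such that $t_k^{-\mu}f$ and its inverse are bounded.
\end{lem}

\begin{proof}
By \eqref{flow} and periodicity, we may take the radius to be $1$ and $b_k$ bounded.
We pass to a subsequence along which $\omega_k\to\omega$ and $\tau_k$ converges.
After applying the isometry $t_k^{-\mu}$, the real forms converge to
\begin{equation}\label{model}
e^{(\omega-\tau_0)/z}z^{-\mu}\,\ci^{\deg/2}A_{Y,\RR}.
\end{equation}
The scalar $\tau_0$ only multiplies frames by $e^{-\bar\tau_0z}$, so take $\tau_0=0$.
For a curve with $\int\omega>0$, the real holomorphic sections are $a+\bar az+2\bar a\omega$ with $a\in\CC$, and their square $4|a|^2\int\omega$ is positive.
In general, the Lefschetz decomposition writes \eqref{model} as a sum of symmetric powers of this case, tensored with the primitive Hodge classes.
It is positive by the Hodge--Riemann relations, and Lemma \ref{stab} concludes.
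\end{proof}

\begin{dfn}
A variety is \textit{good} if it is convergent and has a large radius domain $B$ such that all points of $B^\circ$ are integral and all points of $B$ are positive at all radii $\rho\leq1$.
\end{dfn}

By (S3) and Lemmas \ref{propag} and \ref{lrl}, it suffices to check both conditions on a non-empty open subset of a small enough large radius domain.

\begin{lem}\label{nef}
If $K_Y$ is nef and the quantum product of $Y$ is the cup product, then $Y$ is good, and its only atom is $\Lambda_Y$.
\end{lem}

\begin{proof}
Since $L=e^{-\tau/z}$, only positivity needs a proof, and positivity is invariant under $\ci\NS(Y)_\RR$.
Take $h$ ample and $\tau=-th+O(1)$ with $t$ large.
For $\epsilon\in[0,1]$, consider the map $\zeta\mapsto(\tau-\epsilon\zeta h,\zeta)$ on $\re\zeta>-1$.
The class $K_Y+\epsilon h$ is ample for $\epsilon>0$.
By \eqref{flow} and Lemma \ref{lrl}, this map is positive for $\epsilon=1$.
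For all $\epsilon$ it is positive where $\re\zeta\leq0$, and it is positive for $\re\zeta$ large, locally uniformly in $\epsilon>0$.
So the set of $\epsilon$ for which it is positive is open in $(0,1]$.
It is closed in $[0,1]$ by Lemma \ref{propag}, hence contains $0$.
\end{proof}

\section{Analytic blow-up formula}
\subsection{Iritani's theorem}
Let $\varphi\colon\tY\to Y$ be the blow-up of a subvariety $Z$ of codimension $r\geq2$ with normal bundle $\cN$.
Let $j\colon E\to\tY$ be the exceptional divisor, $\pi\colon E\to Z$ its projection, and $p=-[E]$.
We use the variables $x_i$ of $Y$ on all three varieties, by pulling back the classes $h_i$, and we put $h=\sum h_i$.
On $\tY$, the Novikov monomial is $x^\beta\q^{p\cdot\beta}$ and the parameter is $\tilde\tau$.
We write $y=(x,\tilde\tau)$, and a superscript $\circ$ means restriction to $y=0$.
Finally, we put
$$H'=H_Y\oplus H_Z^{\oplus(r-1)},\qquad \lambda_\nu=(e^{-(2\nu+1)\pi\ci}\q)^{1/(r-1)}\quad(0\leq\nu\leq r-2).$$

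\begin{thm}[{Iritani, \cite[Theorem 5.18]{Iritani} and \cite{Notes}}]\label{Bl}
There are an invertible formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dotsc,\varsigma_{r-2})$ between the spaces of Hodge classes and an isomorphism $\Psi=(\Psi_Y,\Psi_0,\dotsc,\Psi_{r-2})\colon H_\tY\to H'$, which is a formal series in $(y,z)$, with the following properties.
They are homogeneous and equivariant for the Hodge group.
The map $\Psi$ preserves the pairings and the connections, including in the directions $x$ and $\q$.
Moreover, for some constants $c_\nu\neq0$,
\begin{align*}
\tau^\circ&=O(\q^{-1}), & \varsigma_\nu^\circ&=(r-1)\lambda_\nu-c_1(\cN)\log\lambda_\nu+O(\lambda_\nu^{-1}),\\
\Psi_Y^\circ(\varphi^*a)&=a+O(\q^{-1}), & \Psi_\nu^\circ(j_*\pi^*a)&=c_\nu\lambda_\nu^{1-r/2}\big(a+O(\lambda_\nu^{-1})\big).
\end{align*}
\end{thm}

Our $\lambda_\nu$ is the opposite of Iritani's, and we have moved the powers of $\q$ from the Novikov variables of $Z$ into $\varsigma_\nu$ by the divisor equation.
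By homogeneity, we can specialize $\q$ to $1$.
We always do so, except when $\q$ appears explicitly.

\subsection{Initial condition}
At $y=0$, the connection of $\tY$ is regular by Theorem \ref{Bl}, with eigenvalues $0$ and $u_\nu=(r-1)\lambda_\nu$.
Its flat sections $s_\xi$ are defined as before, keeping only curves contracted by $\varphi$.
Fix a small admissible direction $\theta>0$.

\begin{lem}\label{initial}
The point $y=0$ is integral, and $\Psi^\circ$ identifies its atoms with $\Lambda_Y$ and the $r-1$ copies of $\Lambda_Z$.
\end{lem}

\begin{proof}
Two-pointed contracted curves evaluate into $E\times_ZE$.
By dimension, only lines contribute to $p\,\star$, and
\begin{equation}\label{extremal}
p\star a=pa+\q\,j_*\pi^*\pi_*j^*a.
\end{equation}
We have $s_\xi(\q,z)=z^{-\mu}z^{\varphi^*c_1(Y)}s_\xi(\q z^{1-r},1)$.
So we may study $z\to0$ by setting $z=1$ and letting $\q\to\infty$.
Then $s_\xi$ is the solution of $(\q\partial_\q+p\,\star)s=0$ with leading term $(2\pi)^{-n/2}\q^{-p}\hG_\tY\Ch(\xi)$ at $\q=0$.

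Let $\delta_i$ be the Chern roots of $\cN$, and put $e(w)=\prod(w+\delta_i)$.
On $E$ we have $e(p)=0$, and the polynomial $k(w)=e(w)/(w-p)$ satisfies $\pi_*(pk(w))=w$.
Both functions
$$g_0(w)=e^{\pi\ci w}\frac{\prod\Gamma(w+\delta_i)}{\Gamma(1+w)},\qquad g_1(w)=\Gamma(-w)\prod\Gamma(w+\delta_i)$$
satisfy $(w+1)g(w+1)=-e(w)g(w)$.
For such a function $g$, put
$$I(g)=\frac1{2\pi\ci}\,j_*\int_{\re w=1/2}\q^{-w}\hG_Z\,g(w)k(w)\,dw.$$
Shifting the contour by $1$ gives $(\q\partial_\q+p\,\star)I(g)=-j_*\mathrm{Res}_{w=0}\big(\q^{-w}\hG_Zge\big)$.
This vanishes for $g_0$, and equals $j_*(\hG_Y|_Z)=-p\star\varphi^*\hG_Y$ for $g_1$.
The leading term of $I(g)$ at $\q=0$ is the residue of its integrand at $w=0$.
We compare it with the Riemann--Roch formula for $j$ and with the blow-up formula for multiplicative classes,
$$\hG_\tY=\varphi^*\hG_Y-j_*\Big(\hG_Z\,\frac{\Gamma(1-p)\prod\Gamma(1+p+\delta_i)-\prod\Gamma(1+\delta_i)}{p}\Big).$$
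For $\eta\in\Lambda_Z$ and $\xi\in\Lambda_Y$, we obtain
\begin{align*}
s_{j_*\pi^*\eta}&=(2\pi)^{-n/2}\,2\pi\ci\,I(\Ch(\eta)g_0),\\
s_{\varphi^*\xi}&=(2\pi)^{-n/2}\varphi^*\Ch(\xi)\big(\varphi^*\hG_Y+I(g_1)\big).
\end{align*}

Take $\q=e^{\pi\ci}\lambda^{r-1}$ with $\lambda=\lambda_0\to+\infty$.
By Stirling's formula at the saddle point $w=\lambda$, the section $e^{(r-1)\lambda}s_{j_*\pi^*\eta}$ has moderate growth, and
$$(j_*\pi^*a,s_{j_*\pi^*\eta})=c'\lambda^{1-r/2}e^{-(r-1)\lambda}\Big(\int_Za\,\lambda^{c_1(\cN)}\hG_Z\Ch(\eta)+o(1)\Big)$$
with $c'\neq0$.
All other blocks dominate this section, so it lies in $V_{u_0}$ for directions close to $\arg u_0$.
Comparing with the formulas for $\varsigma_0^\circ$ and $\Psi_0^\circ$, we see that $\Psi^\circ$ sends its expansion to a fixed scalar multiple of $s_\eta$.
The scalar is $\pm1$, because $j_*\pi^*$ preserves $\chi$.
The other $\nu$ follow by changing the branch of $\log\q$, which preserves $\Lambda_\tY$.

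Now rotate the direction from $\arg u_\nu$ to $\theta$, through an angle less than $\pi$.
The ray issued from $u_\nu$ never meets $0$.
When it meets another $u_{\nu'}$, its direction is within $\pi/2$ of $\arg u_{\nu'}$, and in this range $V_{u_{\nu'}}$ undergoes no mutation.
So all mutations involved are integral.
Hence $\Lambda_\tY\cap V^\theta_{u_\nu}$ is identified with $\Lambda_Z$ for every $\nu$.

The integral $I(g_1)$ converges for $|\arg\q|<(r+1)\pi/2$ and is $O(|\q|^{-1/2})$.
Thus $s_{\varphi^*\xi}$ has moderate growth on $S_\theta$ and lies in $V_0^\theta$.
Pairing it with $\varphi^*a$ and letting $\q\to+\infty$ shows that $\Psi^\circ$ sends its expansion to $s_\xi$.
We have found semi-orthogonal unimodular sublattices whose ranks add up to that of $\Lambda_\tY$, so their sum is $\Lambda_\tY$.
\end{proof}

\subsection{Convergence}
Put $S_+=S_\theta$ and $S_-=S_{\theta+\pi}$.
Let $\phi_\pm(\arg z)$ be a smooth partition of unity subordinate to these sectors.

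\begin{pro}\label{conv}
The variety $\tY$ is convergent if and only if $Y$ and $Z$ are.
In that case, for small $y$ there are flat isomorphisms $\Psi_\pm\colon H_\tY\to H'$ over $S_\pm$ with a common asymptotic expansion, invertible over $\CC[[z]]$.
They induce isomorphisms of Hodge structures $\Lambda_\tY\simeq\Lambda_Y\oplus\Lambda_Z^{\oplus(r-1)}$ and satisfy $(\Psi_-(-z)a,\Psi_+(z)b)=(a,b)$.
\end{pro}

\begin{proof}
A non-zero invariant of $\tY$ with $k$ insertions satisfies $|p\cdot\beta|\leq C(1+h\cdot\beta+k)$, by the dimension equation and the ampleness of $Ch+p$.
Moreover, $\varphi_*\beta$ and the insertions determine $p\cdot\beta$.
By Remark \ref{bernstein}, convergence of each of the three varieties can therefore be tested at $\q=1$, near the initial point of Theorem \ref{Bl}.

Let $G(y,z)$ be the formal series with $G^\circ=\id$ such that $G\prod x_i^{-h_i/z}$ is flat in the directions of $y$.
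Define $G'$ in the same way for $H'$, using as coordinates $x$, $\tau-\tau^\circ$ and the $\varsigma_\nu-\varsigma_\nu^\circ$.
Their coefficients are polynomials in $z^{-1}$, and both equal $\id$ at $z=\infty$.
Uniqueness of flat sections gives
\begin{equation}\label{birk}
\Psi=G'\,\Psi^\circ\,G^{-1}.
\end{equation}
As in \cite[Section 5.8]{Iritani}, each of $G$ and $G'$ determines the other by Birkhoff factorization.

Assume that $Y$ and $Z$ are convergent.
Write the quantum product along the radial vector field as $h+\sum_{l\geq1}M_l$, with $M_l$ homogeneous of degree $l$ in our coordinates.
The homogeneous parts of $G'$ satisfy
$$(k+z^{-1}\mathrm{ad}\,h)G'_k=-z^{-1}\sum_{l\geq1}M_lG'_{k-l}.$$
As $\mathrm{ad}\,h$ is nilpotent, induction gives $\|G'_k\|\leq(C\sigma)^k\prod_{l\leq k}(1+1/(l|z|))^C$ when the coordinates have size at most $\sigma$.
The binomial series gives $\prod_{l\leq k}(1+a/l)\leq\epsilon^{-k}(1-\epsilon)^{-a-1}$ for $0<\epsilon<1$.
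The inverse of $G'(z)$ is the adjoint of $G'(-z)$.
So for each $\epsilon>0$ and for small enough $\sigma$, the series $G'$ converges and
\begin{equation}\label{type}
\|G'^{\pm1}\|\leq Ce^{\epsilon/|z|}.
\end{equation}

By (S1), $\Psi^\circ$ is the expansion on $S_\pm$ of a unique flat isomorphism $F_\pm$.
On the overlaps, $F_-F_+^{-1}$ is unipotent and equals $\id+O(e^{-c/|z|})$.
Thus $F=\phi_+F_++\phi_-F_-$ is smooth and invertible on the disc, including at $z=0$.
By \eqref{type}, the form $\gamma=G'(\bar\partial F)F^{-1}G'^{-1}$ is smooth, vanishes to infinite order at $z=0$, and is holomorphic in the parameters.
Use $G'F$ to glue the trivial bundle $H_\tY$ on $\PP^1\setminus\{0\}$ to the bundle $(H',\bar\partial-\gamma)$ on the disc.
We get a holomorphic family of bundles on $\PP^1$, which is trivial at the initial point and hence nearby.

A trivialization gives a matrix $G_1$, holomorphic in the parameters and in $z\neq0$, equal to $\id$ at $z=\infty$, such that $G'FG_1^{-1}$ is smooth and invertible at $z=0$.
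The Taylor series of this product involves only $z$.
Expanding in the parameters and using uniqueness in \eqref{birk}, we find $G_1=G$.
Since $G\,1=1-\tilde\tau/z+O(z^{-2})$, the change of variables converges.
The derivatives of the $z^{-1}$-coefficient of $G$ give the quantum product, so $\tY$ is convergent.
The converse is the same argument with $G$ and $G'$ exchanged.

Finally, put $\Psi_\pm=G'F_\pm G^{-1}$.
These maps differ from $G'FG^{-1}$ by exponentially small terms, and they act on flat sections as $F_\pm$ do.
The remaining assertions follow from Lemma \ref{initial} and the uniqueness of $F_\pm$.
\end{proof}

\subsection{Positivity under a blow-up}
We assume that the three varieties are convergent.
For $\ell$ large, let $U_\ell$ be the set of $y$ with $x_i=e^{-\ell}$ and $|\tilde\tau|<e^{-\ell}$.
It corresponds to open sets of parameters $\tilde\tau-\ell h$, $\tau-\ell h$, and $\varsigma_\nu-\ell h$ on $\tY$, $Y$, and $Z$.
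As $\ell\to\infty$, we get large radius sequences on $Y$ and $Z$.
On $\tY$, we get one after applying \eqref{flow} with $\rho=e^{\delta\ell}$, for any fixed small $\delta>0$, because $h+\delta c_1(\tY)$ is ample.

\begin{lem}\label{neck}
There is $\delta>0$ such that, for every $t_0$ and all large $\ell$, the variety $\tY$ is positive on $U_\ell$ at all radii $e^t$ with $-t_0\leq t\leq\delta\ell$.
\end{lem}

\begin{proof}
It suffices to find a positive term in any sequence with $\ell\to\infty$, $t$ bounded below and $t/\ell\to0$.
We may assume that $t$ converges in $\RR\cup\{+\infty\}$.
Identify $A_\tY$ with $A_Y\oplus(A_Z\otimes H_{\PP^{r-2}})$ through $\varphi^*$ and $a\otimes p^l\mapsto\ci\,j_*(p^l\pi^*a)$.
The class $h$ satisfies hard Lefschetz for the grading $W=\mu_Y\oplus(\mu_Z\otimes\id)$.
So an operator commuting with $h$ has only components of non-negative $W$-degree.

We list the components of degree zero.
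A class of positive degree acts by zero on $A_Y$, and by its restriction to a fibre of $\pi$ on the second summand.
By \eqref{extremal}, the operator $p\,\star$ acts there as in the small quantum cohomology of $\PP^{r-2}$ with parameter $-\q$.
The class $\hG_\tY$ acts there by $\hG_{\PP^{r-2}}\cdot\pi p/\sin(\pi p)$.
This last factor preserves the real form, as does the factor $e^{\pi\ci p}$ caused by the sign of $\q$.
The pairing of two classes vanishes when their $W$-degrees have positive sum.
When the sum is zero, it is the pairing of $Y\sqcup(Z\times\PP^{r-2})$.

Reduce to radius $1$ by \eqref{flow}.
This replaces $\q=1$ by $e^{-(r-1)t}$, and $\ell h$ by $\ell h+t\varphi^*c_1(Y)$.
Put $t_+=\max(t,1)$ and apply $(\ell/t_+)^{-W}t_+^{-\mu}$.
The factor $G=\id+O(e^{-\ell})$ is conjugated by operators of size $e^{o(\ell)}$, so it tends to $\id$.
Components of positive $W$-degree tend to zero.
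If $t\to\infty$, so do the terms $O(\q)$ and $\hG_\tY-1$.
Hence the real forms and the pairings converge.

The limit on $A_Y$ is the model \eqref{model}.
On the second summand, it is the tensor product of this model for $Z$ with a structure on $H_{\PP^{r-2}}$.
The latter is again \eqref{model} if $t\to\infty$, and otherwise is isomorphic to the small quantum cohomology of $\PP^{r-2}$.
This is positive for every parameter by Sabbah's theorem on tame functions \cite[Theorem 4.10]{Sabbah}, since the mirror isomorphism respects the $\hG$-real structure \cite[Theorem 4.11]{Iint}; the sign is fixed by Lemma \ref{lrl}.
We conclude by Lemma \ref{stab}.
\end{proof}

\begin{pro}\label{glue}
For $\ell$ large and $y\in U_\ell$, the variety $\tY$ is positive at all radii $\rho\leq1$ if and only if $Y$ and all copies of $Z$ are.
\end{pro}

\begin{proof}
We work on Hodge classes and write $\rho=e^{-\zeta}$ and $z=e^{-\zeta}v$.
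Constants are independent of $\ell$ and $y$.
Index the summands of $H'$ by $i$, and let $u_i$ be their eigenvalues at $y=0$.
Their spectra at $y$ lie within $\epsilon$ of $u_i$, where $\epsilon\to0$ as $\ell\to\infty$.
On the overlaps of $S_\pm$, the automorphism $J=\Psi_-\Psi_+^{-1}$ is flat.
Since $G'$ is block diagonal, the non-zero blocks $J_{ik}$ of $J-\id$ satisfy $\re((u_i-u_k)/v)\geq c/|v|$.
We measure them in positive frames of the summands.

At $\zeta=0$, we have $\|J\|\leq e^{C/|v|}$.
Indeed, $J^\circ$ commutes with $h$ and $G'=\id+O(e^{-\ell})$ on $|v|=1$, so $\ell^{-\mu}J\ell^\mu$ is bounded there.
The matrix $\ell^{-\mu}\kappa\ell^\mu$ is also bounded, and the estimate follows from flatness in $z$ and Lemma \ref{lrl}.

Fix $\delta_1\in(0,1)$, and suppose that $H'$ is positive on $[-1,\zeta_1+\delta_1)$.
After removing the scalar $u_i$, estimate \eqref{simpson} bounds the Higgs field of the $i$-th summand:
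$$\|\Theta_i-e^\zeta u_i\|\leq C(\delta_1^{-1}+\epsilon e^\zeta)\qquad(0\leq\zeta\leq\zeta_1).$$
Note that $\re(v\bar a)=|v|^2\re(a/v)$.
By \eqref{tt}, we get
$$\partial_\zeta\log\|J_{ik}\|\leq|v|^{-1}\big(-ce^\zeta+C\delta_1^{-1}+C\epsilon e^\zeta\big).$$
So there is $\zeta_0$, depending only on $\delta_1$, such that for $\ell$ large
\begin{equation}\label{jump}
\|J-\id\|\leq\exp\big(-ce^{\zeta}/(2|v|)\big)\qquad(\zeta_0\leq\zeta\leq\zeta_1).
\end{equation}
The isomorphism $\Phi=\phi_+\Psi_++\phi_-\Psi_-$ is real, and it preserves the pairing in the direction $\theta$.
Moreover, $\|(\bar\partial\Phi)\Phi^{-1}\|\leq C|v|^{-1}\|J-\id\|$.
Enlarging $\zeta_0$, we can apply Lemma \ref{stab}.
It shows that $\tY$ is positive on $[\zeta_0,\zeta_1]$, and that $\Phi^{\pm1}$ has norm at most $2$ in the positive frames.
By Lemmas \ref{lrl} and \ref{neck}, both sides are positive on $[-1,\zeta_0+1]$ for $\ell$ large.
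This proves the ``if'' part.

Conversely, assume that $\tY$ is positive for all $\zeta\geq0$.
By \eqref{simpson}, its Higgs field is at most $Ce^\zeta$, with $C$ independent of $\delta_1$.
Suppose that $H'$ first fails to be positive at $\zeta_*>\zeta_0+1$.
At $\zeta_*-\delta_1$, the bound \eqref{jump} holds up to a factor $4$ for $\Psi_+^{-1}\Psi_-=\Phi^{-1}J\Phi$, in the positive frame of $\tY$.
By \eqref{tt}, moving to $\zeta_*$ multiplies it by at most $\exp(C\delta_1e^{\zeta_*}/|v|)$.
If $\delta_1$ was chosen small and $\zeta_0$ large, Lemma \ref{stab} applies at $\zeta_*$ to the image of this frame under $\Phi$.
So $H'$ is positive at $\zeta_*$, a contradiction.
\end{proof}

\begin{thm}\label{good}
The variety $\tY$ is good if and only if $Y$ and $Z$ are.
In that case, for $\ell$ large and $y$ in a dense open subset of $U_\ell$, an isomorphism over $\CC[[z]]$ identifies the atoms of $\tY$ with those of $Y$ and of the copies of $Z$.
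It preserves $\chi$ and the Hodge structures.
\end{thm}

\begin{proof}
Proposition \ref{conv} transfers convergence and regularity.
The spectra of the summands of $H'$ are disjoint.
For an admissible direction close to $\theta$, the map $\Psi_+$ matches the spaces $V_u$ and the lattices, so it transfers integrality and identifies the atoms.
Proposition \ref{glue} transfers positivity on $U_\ell$.
Lemma \ref{neck} and \eqref{flow} carry these properties between $U_\ell$ and an open subset of a large radius domain of $\tY$.
We have seen that an open subset suffices.
\end{proof}

\begin{cor}\label{birgood}
Projective spaces and varieties of dimension at most $2$ are good.
A fourfold birational to a good fourfold is good.
\end{cor}

\begin{proof}
Let $V$ be a point or a curve of positive genus, let $V_1$ be an elliptic curve, and let $k\geq1$.
The three varieties $V\subset V\times V_1\subset V\times V_1^{k+2}$ are good by Lemma \ref{nef}.
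Blowing up $V$ and then the strict transform of $V\times V_1$ gives a good variety.
The same variety is obtained by blowing up $V\times V_1$ and then the preimage $V\times\PP^k$ of $V$.
So $V\times\PP^k$ is good.
Lemma \ref{nef} also applies to surfaces with nef canonical class, since their spaces of unpointed rational curves have negative virtual dimension.
Every surface is related to one of these surfaces by blow-ups of points.
The last assertion follows from weak factorization \cite{AKMW}.
\end{proof}

\section{Rational curves on modular varieties}
\begin{nt}\label{modular}
Let $N$ be an integral lattice of signature $(2,m)$ with $m\leq20$.
We put
$$\cD=\{\omega\in\PP(N_\CC)~|~(\omega,\omega)=0,~(\omega,\bar\omega)>0\},\quad \Gamma=\{\gamma\in O(N)~|~(\gamma-1)N^*\subset N\}.$$
Let $\bK$ be the Baily--Borel compactification of $\cK=\Gamma\backslash\cD$.
A \textit{lifted curve} is an irreducible component of the preimage in $\cD$ of a rational curve of $\bK$ meeting $\cK$.
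At $\omega\in\cD$, we put $\varrho(v)=2|(v,\omega)|^2/(\omega,\bar\omega)$ for $v\in N_\RR$.
Covolumes refer to the Hodge norm $\|v\|^2=2\varrho(v)-(v,v)$.
For a Euclidean lattice $L$, we put $\vartheta(L)=\sum_{v\in L}e^{-\pi\|v\|^2}$.
\end{nt}

\begin{thm}\label{curves}
There is an effectively computable absolute constant $D_0$ such that every lifted curve lies in $\PP(M_\CC)$, for a primitive sublattice $M\subset N$ of signature $(2,*)$ with $|\disc M|\leq D_0$.
If the rational curve meets the boundary, then every sublattice $M$ with the lifted curve in $\PP(M_\CC)$ contains a non-zero isotropic vector.
\end{thm}

\begin{proof}
Let $\cC$ be the normalization of the lifted curve and $\Gamma_\cC\subset\Gamma$ its stabilizer.
The quotient $\Gamma_\cC\backslash\cC$ is $\PP^1$ minus finitely many cusps, and $\Gamma_\cC$ is finitely generated.
Let $\Delta\subset\PP^1$ be the finite set of cusps and branch points.
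Put $dd^c=\frac{\ci}{2\pi}\partial\bar\partial$ and $\Omega=-dd^c\log(\omega,\bar\omega)$.
The Ahlfors--Schwarz lemma bounds $\Omega$ by a multiple of the hyperbolic area form of $\PP^1\setminus\Delta$, so
\begin{equation}\label{schwarz}
0<\int_{\PP^1}\Omega\leq C\,\#\Delta.
\end{equation}
Constants in this proof are absolute unless stated otherwise.

\textit{Step 1: a Green function.}
Let $K\subset N$ be the negative definite lattice of vectors orthogonal to the whole curve.
Fix $0<s<1$, put $L=\sqrt sN$, and consider the measure
$$\mathfrak m=\sum_{v\in L}\delta_v+\covol(L)^{-1}\sum_{v\in L^*}\delta_v.$$
For a negative definite subspace $U\subset N_\RR$, put $\mathfrak w(U)=\int_Ue^{\pi(v,v)}d\mathfrak m$.
With $E_1(t)=\int_t^\infty e^{-a}da/a$, we define on $\cC$ the $\Gamma_\cC$-invariant function
$$g=\int_{v\notin K_\RR}e^{\pi(v,v)}E_1(2\pi\varrho(v))\,d\mathfrak m\ \geq0.$$

We check that $g$ is locally integrable; here the constants depend on the curve and on $s$.
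Let $K'\subset N_\RR$ be the space of real vectors orthogonal to the curve, and fix the Hodge norm at one point of $\cC$.
The group $\Gamma_\cC$ preserves $K'$ and $K'^\perp$, and acts isometrically on $K'$.
Let $v\notin K_\RR$ be a vector of $L$ or $L^*$.
Its orbit is infinite, by the theorem of the fixed part.
Counting lattice points, we find a word of length at most $C(1+\|v\|)^{22}$ in fixed generators that moves $v$ out of the ball of radius $\|v\|+1$.
So the component of $v$ in $K'^\perp$ has norm at least $\exp(-C(1+\|v\|)^{22})$.
The local $L^1$-norm of $\log\varrho(v)$ therefore grows polynomially in $\|v\|$.
The integrand of $g$ is at most $Ce^{-\pi\|v\|^2}(1+|\log\varrho(v)|)$, which proves the claim.

We have $dd^c\log\varrho(v)=\Omega+[v^\perp]$.
This gives Kudla's equation \cite{Kudla}
$$dd^c\big(e^{\pi(v,v)}E_1(2\pi\varrho(v))\big)=\psi(v)-e^{\pi(v,v)}[v^\perp],$$
where $\psi$ is the Kudla--Millson form.
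At a point where $(\omega,\bar\omega)=1$ and $a=d\omega/dw$ is orthogonal to $\bar\omega$, it is
$$\psi(v)=e^{-\pi\|v\|^2}\big(4\pi|(v,a)|^2-\|a\|^2\big)\tfrac{\ci}{2\pi}\,dw\wedge d\bar w.$$
This is a sum of Hermite functions of degree two, so its Fourier transform is $-\psi$.
Poisson summation gives $\int\psi\,d\mathfrak m=0$.
On $K_\RR$, we have $\psi(v)=-e^{\pi(v,v)}\Omega$.
Hence $\mathfrak w(K_\RR)\Omega-dd^cg$ is a positive measure on $\cC$, whose mass at a point $\omega$ is at least $\mathfrak w(\omega^\perp)-\mathfrak w(K_\RR)$.

Since $g\geq0$ and $\Omega$ has finite mass, this measure descends and extends across the cusps.
We obtain a positive measure $\nu$ on $\PP^1$ of total mass $\mathfrak w(K_\RR)\int\Omega$.
At a cusp $w=0$, its mass is at least $\liminf g/\log|w|^{-2}$.
By \eqref{schwarz}, some point of $\Delta$ has mass at most $C\,\mathfrak w(K_\RR)$.

\textit{Step 2: local masses.}
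Put $\vartheta_0=\vartheta(\sqrt sK)\geq1$.
We claim that each point of $\Delta$ has mass at least $cs^{-1/2}\vartheta_0-\mathfrak w(K_\RR)$.

Consider a branch point.
It comes from an element $\gamma\in\Gamma_\cC$ of finite order that fixes a point $\omega$ and acts non-trivially on $\cC$.
Orders of such elements are bounded, so it suffices to show that $\mathfrak w(\omega^\perp)\geq cs^{-1/2}\vartheta_0$.
Let $I$ be the saturation of $(\gamma-1)N$.
Then $(\gamma-1)I^*\subset I$, so $|\disc I|\leq2^{22}$.
According to the eigenvalue of $\gamma$ on $\omega$, we have either $\omega\perp I$ or $\omega\in\PP(I_\CC)$.

In the first case, $I$ is negative definite and is not contained in $K$.
By Minkowski's second theorem, there is $v\in I\setminus K$ with $\|v\|\leq C$.
Grouping the terms $k$ and $-k$, we get
$$\mathfrak w(\omega^\perp)\geq\sum_{l\in\ZZ}\sum_{k\in K}e^{-\pi s\|k+lv\|^2}\geq\vartheta_0\sum_{l\in\ZZ}e^{-\pi sl^2\|v\|^2}\geq cs^{-1/2}\vartheta_0.$$
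In the second case, Poisson summation on $L^*\cap I^\perp$ gives
$$\mathfrak w(\omega^\perp)\geq\frac{\vartheta(L/\sqrt sI)}{\covol(\sqrt sI)}\geq cs^{-\rk I/2}\,\vartheta(L/\sqrt sI).$$
The integral definite lattice $K\cap I$ has rank at most $\rk I-2$.
Summing over its cosets in $K$, we find
$$\vartheta_0\leq\vartheta(\sqrt s(K\cap I))\,\vartheta(L/\sqrt sI)\leq Cs^{1-\rk I/2}\,\vartheta(L/\sqrt sI).$$
So $\mathfrak w(\omega^\perp)\geq cs^{-1}\vartheta_0$.

Now consider a cusp $w=0$, and put $t=\log|w|^{-2}$.
A bounded power of the local monodromy is a unipotent element $\gamma\neq1$ of $\Gamma_\cC$.
By the Schwarz lemma, it moves $\omega$ by a distance at most $C/t$ for $t$ large.
So its singular values are $e^{a_i}$ with $|a_i|\leq C/t$ and $\sum a_i=0$.
As $\gamma$ is unipotent, the squared Hilbert--Schmidt norm of $\gamma-1$ is $\sum(e^{2a_i}-1)\leq C/t^2$.

Let $l$ be maximal with $(\gamma-1)^l\neq0$, and let $I$ be the saturated image of $(\gamma-1)^l$.
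It is isotropic, and it is orthogonal to $K$ because $\gamma$ acts trivially on this definite lattice.
This already proves the last assertion of the theorem.
Since $\gamma\in\Gamma$, the map $(\gamma-1)^l$ is a non-degenerate integral tensor in $I\otimes I$, and it is skew if $l=1$.
Taking its determinant gives $\covol(I)^2\leq(C/t)^{l\rk I}\leq C/t^2$.
Thus $\sqrt sI$ has at least $cs^{-1/2}t-1$ non-zero vectors of norm at most $1$.
Their translates by $\sqrt sK$ show that $\liminf g/t\geq cs^{-1/2}\vartheta_0$.
The claim is proved.

\textit{Step 3: conclusion.}
The two steps give $\mathfrak w(K_\RR)\geq cs^{-1/2}\vartheta_0$.
We fix $s$ so that the right side is at least $2\vartheta_0$.
By the definition of $\mathfrak m$, this yields $\vartheta(L^*\cap K_\RR)\geq\covol(L)$.
By Minkowski's second theorem, there is a primitive sublattice $L_1\subset L^*\cap K_\RR$, possibly zero, with $\vartheta(L^*\cap K_\RR)\leq C/\covol(L_1)$.
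Then $M=N\cap L_1^\perp$ satisfies $\covol(\sqrt sM)=\covol(L)\covol(L_1)\leq C$, as required.
\end{proof}

\begin{cor}\label{chain}
Let $N_0\subset N$ be a primitive positive definite sublattice of rank $2$ and discriminant at most $4$, and let $\omega_0\in\cD\cap\PP(N_{0,\CC})$.
There is a primitive sublattice $M\supset N_0$ with $|\disc M|\leq4D_0^{20}$ such that $\PP(M_\CC)$ contains every connected chain of lifted curves through $\omega_0$.
\end{cor}

\begin{proof}
Start with $M=N_0$.
Suppose that a lifted curve meets $\PP(M_\CC)$ without being contained in it, and let $M'$ be its lattice from Theorem \ref{curves}.
The real span of $M\cap M'$ contains the positive plane of the intersection point, so this lattice is non-degenerate.
At this point, we have $\covol(M+M')\covol(M\cap M')\leq\covol(M)\covol(M')$.
Replacing $M$ by the saturation of $M+M'$ therefore multiplies its discriminant by at most $D_0$.
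The rank increases, so this happens at most $20$ times.
\end{proof}

\section{Birational geometry of fourfolds}
\subsection{The period of a K3 atom}
Let $Y$ be a surface, or a good fourfold with $h^{2,0}=0$.
Then $A_Y^\perp\subset H_Y$ lies in the middle degree.
On this space, $\mu$, $c_1(Y)$ and $\hG_Y-1$ act by zero, so $s_\xi$ is a constant multiple of $e^{-\kappa_\tau/z}\ch(\xi)$.
Thus the transcendental parts of the atoms span the eigenspaces of $\kappa_\tau$ on $A_Y^\perp$.
By (S3) and analytic continuation, these eigenspaces do not depend on $\tau\in B^\circ$; compare \cite{Guere}.
Consequently, an atom with transcendental part $T\neq0$ has a single-valued eigenvalue $u(\tau)$.
It forms a local system on $B^\circ/2\pi\ci\NS(Y)$ whose monodromy is trivial on $T$.

\begin{dfn}
Such an atom is a \textit{K3 atom} if the following two conditions hold.
\begin{itemize}
\item With the form $-\chi$, it is isometric to the Mukai lattice of a K3 surface and has the same Hodge numbers.
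\item At each $\tau\in B^\circ$, there is an isotropic line $\omega$ in $\Lambda_u\otimes\CC$ such that the expansion of $e^{u/z}s_v$ has no pole for $v\in\omega^\perp$.
\end{itemize}
\end{dfn}

These expansions are Laurent series in $z$, because the symmetry of $\chi$ makes the formal monodromy trivial.
The second condition is closed analytic, so it suffices to check it on a non-pluripolar set.
The atom of a K3 surface is a K3 atom, with $\omega$ spanned by $\exp(\tau_2/2\pi\ci)$.

Fix a Hodge isometry of a K3 atom with a reference lattice $\Lambda$.
Let $N\subset\Lambda$ be the lattice of Hodge classes, which has signature $(2,*)$, and use Notation \ref{modular}.
As $\Lambda$ is unimodular, $\Gamma$ is the group of its isometries that are trivial on $T=N^\perp$.

\begin{lem}\label{period}
The line $\omega$ is unique and belongs to $\cD$.
It defines a locally liftable holomorphic map $\wp\colon B^\circ\to\cK$.
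\end{lem}

\begin{proof}
Mochizuki \cite[Theorem 8.14 and Corollary 8.15]{Mochizuki} proved that, if a TERP structure is positive at all small radii, then so is each of its regular singular blocks.
Let $0\neq v\in N_\RR$ be such that $e^{u/z}s_v$ has no pole.
This is a holomorphic section of the block that is real on every circle, so $\chi(v,v)>0$.
Such vectors therefore form a negative definite subspace of $N_\RR$.
In particular, some section has a pole, so $\omega$ is unique and varies holomorphically.
It lies in $N_\CC$, since transcendental sections have no pole.
Finally, $\omega^\perp\cap N_\RR$ is negative definite, which forces $\omega\in\cD$.
\end{proof}

A \textit{limit period} of the atom is a limit in $\bK$ of $\wp$ along a large radius sequence contained in $B^\circ$.

\begin{lem}\label{limits}
Any two limit periods are equal or joined by a chain of rational curves in $\bK$.
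\end{lem}

\begin{proof}
Choose a basis of ample classes $h_i$, and use the coordinates $(x,\tau_4,\tau_6,\dotsc)$ with $\tau_0=0$ and $\tau_2=\sum h_i\log x_i$.
Then $\wp$ is defined on a small polydisc minus an analytic hypersurface.
After blow-ups with smooth centers, this hypersurface has normal crossings, and $\wp$ extends to a map to $\bK$ by Borel's theorem \cite{Borel}.
The fibre over the origin is rationally chain connected, by induction on the blow-ups.
Its image contains all limits of $\wp$ at the origin.

Take a large radius sequence.
Passing to a subsequence, we may assume that $\omega_k$ converges to an interior point of the cone spanned by some basis $(h_i)$.
Apply \eqref{flow} with $\rho=1/t_k$ and remove the component of degree zero.
This does not change the periods, and the new sequence tends to the origin of the polydisc.
If two such cones have a common interior point, the two polydiscs share a sequence tending to both origins, hence share a limit period.
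We conclude by connectedness of the ample cone.
\end{proof}

\begin{pro}\label{track}
Let $Y$ be a good fourfold with $h^{2,0}=0$, and let $Y'$ be birational to $Y$.
An atom of $Y$ with non-zero transcendental part is Hodge isometric to an atom of $Y'$, or to $\Lambda_\Sigma$ for a minimal surface $\Sigma$.
If the first atom is a K3 atom, so is the second, and the isometry can be chosen so that their limit periods are equal or joined by chains of rational curves.
In that case, $\Sigma$ can only be a K3 surface, whose limit periods lie in $\bK\setminus\cK$.
\end{pro}

\begin{proof}
Follow the atom along a weak factorization by means of Theorem \ref{good}.
It either reaches $Y'$, or becomes an atom of the center of a blow-down.
Such a center is a surface with $p_g>0$.
We then follow the atom to its minimal model $\Sigma$, and Lemma \ref{nef} applies.

Each identification holds on an open set of parameters, so it preserves K3 atoms and their periods.
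At each step, choose a general point of $U_\ell$ and let $\ell\to\infty$.
There are finitely many atoms, and $T$ has finitely many Hodge isometries.
So the identification is constant modulo $\Gamma$ along a subsequence.
By compactness of $\bK$, consecutive atoms have a common limit period, and Lemma \ref{limits} gives the chains.

If $\Lambda_\Sigma$ is a K3 atom, then $\chi$ is symmetric and $K_\Sigma$ is numerically trivial.
The rank being $24$, the surface is a K3 surface.
Along a large radius sequence, the Hodge norm of the point class at $\exp(\tau_2/2\pi\ci)$ tends to zero, so the period leaves every compact subset of $\cK$.
\end{proof}

\subsection{Cubic and Gushel--Mukai fourfolds}
In both families, $H_X=H^{\mathrm{amb}}\oplus P_{X,\CC}$, where $P_X$ has signature $(20,2)$ and discriminant $3$ or $4$ respectively.
Let $h$ be the hyperplane class.
We use the following facts.
\begin{itemize}
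\item[(F1)] The monodromy fixes $H^{\mathrm{amb}}$ and is Zariski dense in $O(P_{X,\CC})$, see \cite[Section 4.4]{Deligne}.
So this group preserves Gromov--Witten invariants.
\item[(F2)] For $\tau\in\CC h$, the operator $\kappa_\tau$ vanishes on $P_X$.
Its eigenvalue $0$ has multiplicity $24$, and its other eigenvalues are simple \cite{KKPY,BMP}.
\item[(F3)] The Chern character identifies $\{\xi\in\Lambda_X~|~\ch(\xi)\in P_{X,\QQ}\}$, endowed with $\chi$, with $P_X$, see \cite{AT,Pertusi}.
\item[(F4)] Each family has a rational member $X_1$ with $\rk T_{X_1}=21$, see \cite{Hassett,DIM}.
\end{itemize}

\begin{pro}\label{gepner}
Every smooth cubic or GM fourfold $X$ is good, and the atom containing $T_X$ is a K3 atom $\Lambda$.
It contains $P_X(1)$ as a primitive sublattice, whose orthogonal complement $N_0$ is isometric to $A_2$ or $A_1^{\oplus2}$ respectively.
One of its limit periods is the class of a point $\omega_X\in\cD\cap\PP(N_{0,\CC})$.
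\end{pro}

\begin{proof}
The fourfold $X_1$ is good by Corollary \ref{birgood}.
As $T_{X_1}$ is irreducible, it lies in one atom.
By Proposition \ref{track}, this atom is $\Lambda_\Sigma$ for a minimal surface with $p_g=1$ and $\rk T_\Sigma=21$.
Noether's formula gives $b_2(\Sigma)=22-8q(\Sigma)-K_\Sigma^2$.
So $q(\Sigma)=K_\Sigma^2=0$, the Picard number is one, and $\Sigma$ is a K3 surface.
Thus the atom is a K3 atom.
It has rank $24$, so (F2) shows that $-th\in B^\circ$ for $t$ large, and that its eigenvalue there is $0$.

Identify $H_X$ with $H_{X_1}$ by parallel transport, and let $a$ span the Hodge classes of $P_{X_1}$.
By (F1), the Gromov--Witten potential depends on the component of $\tau$ in $P_{X,\CC}$ only through its square.
It converges on $H^{\mathrm{amb}}\oplus\CC a$, so $X$ is convergent.

Consider the parameters $\tau^{\mathrm{amb}}+b$ close to $-th$, where $b$ is a real element of $A_X\cap P_{X,\CC}$.
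They form a non-pluripolar subset of $A_X$.
An element of $O(P_{X,\RR})$ sends $b$ into $\RR a$, and it preserves the connection, the pairing, and the real span of the $s_\xi$.
So the spectrum, regularity, and the condition on poles transfer from $X_1$ to these parameters.
The connection on $A_X$ splits into its restriction to $H^{\mathrm{amb}}+\CC b$ and the orthogonal complement.
The first summand is positive at all radii $\rho\leq1$, by comparison with $X_1$.
On the second, $\mu$ vanishes, $\kappa$ is a scalar by Schur's lemma, and $\chi$ is positive definite; so it is positive too.

It follows that $-th$ lies in $B^\circ$ for $X$ as well.
Integrality at this point does not depend on the complex structure.
By (S3) and Lemma \ref{propag}, $X$ is good and its atom is a K3 atom.
At $-th$, the sections $s_\xi$ with $\ch(\xi)\in P_X$ are constant by (F2).
They lie in the atom and have no pole, so the period is orthogonal to $P_X$ for all large $t$.
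By (F3), $N_0$ is even and positive definite, of rank $2$ and discriminant $3$ or $4$.
\end{proof}

\begin{thm}\label{main}
There is an effectively computable $D$ such that the following holds for every smooth cubic or GM fourfold $X$.
\begin{enumerate}
\item If $X$ is not special of any discriminant $d\leq D$, then a smooth cubic or GM fourfold $X'$ is birational to $X$ if and only if $P_{X'}$ and $P_X$ are Hodge isometric.
\item If $X$ is not special of any isotropic discriminant $d\leq D$, then the smooth cubic and GM fourfolds $X'$ birational to $X$ give at most $D$ Hodge isometry classes $P_{X'}$, and $X$ is not birational to a fourfold with $h^{3,1}=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M\supset N_0$ be given by Corollary \ref{chain} for the point $\omega_X$.
The orthogonal complement of $N_0$ in $M$ is definite of bounded discriminant.
So the pair $N_0\subset M$ belongs to a finite computable list, independent of $X$.
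For each pair with $M\neq N_0$, choose a primitive sublattice $M_3\subset M$ of rank $3$ containing $N_0$.
If $M$ has a non-zero isotropic vector, we choose $M_3$ to contain one.

The orthogonal complement of $M_3$ in $\Lambda$ is the orthogonal complement of a Hodge class in $P_X$.
Hence $X$ is special of discriminant $d=|\disc M_3|$.
Over $\QQ$, we have $M_3\simeq N_0\oplus\langle-d/\disc N_0\rangle$, and this form represents zero exactly when $d$ is isotropic.
Take $D$ larger than all these $d$.
Then $M=N_0$ in case (1), and $M$ has no non-zero isotropic vector in both cases.

By Theorem \ref{curves}, a chain of rational curves starting from the class of $\omega_X$ therefore never meets the boundary.
It lifts to a chain through $\omega_X$, which lies in $\PP(M_\CC)$.
So the surface case of Proposition \ref{track} cannot occur, and every fourfold birational to $X$ has $h^{3,1}\neq0$.

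Let $X'$ be a cubic or GM fourfold birational to $X$.
Proposition \ref{track} gives a Hodge isometry from its K3 atom to $\Lambda$.
After composing it with an element of $\Gamma$, we may assume that it sends $\omega_{X'}$ into $\PP(M_\CC)$.
It then sends the lattice $N_0'$ of $X'$ into $M$, and $P_{X'}(1)$ onto the orthogonal complement of this image.
The isometries of $M$ acting trivially on $M^*/M$ extend to Hodge isometries of $\Lambda$.
They have finitely many orbits on the sublattices of $M$ isometric to $A_2$ or $A_1^{\oplus2}$.
Enlarging $D$ proves (2).

In case (1), we get $N_0'=N_0$, hence $P_{X'}\simeq P_X$.
Conversely, such an isometry forces $X$ and $X'$ to belong to the same family.
Cubics are then isomorphic by Voisin's Torelli theorem \cite{Voisin}.
GM fourfolds then have isomorphic or dual EPW sextics \cite{DK2,OG}, and are birational by \cite[Corollary 4.16 and Theorem 4.20]{DK1}.
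\end{proof}

\subsection{Verra fourfolds}
Recall that a Verra fourfold is a double cover of $\PP^2\times\PP^2$ with a smooth branch divisor of bidegree $(2,2)$.
Each projection makes it a quadric surface bundle with a sextic discriminant curve.
It is rational if one of the two bundles has a rational section.
This is the case when one of the sextics is singular: the fibre over a singular point contains a plane, which is a section of the other projection \cite{BGMP}.

Let $(S,h)$ be a double plane branched along a smooth sextic.
A class $b\in H^2(S,\ZZ/2)$ defines a Brauer class $\alpha$, which depends only on $b$ modulo $\NS(S)$.
It vanishes exactly when $b$ is zero on $T_S$.
We represent $b$ by an integral class; then $b^2$ is well defined modulo $4$.
The class $\alpha$ is represented by a conic over $\CC(S)$ \cite{deJong}.
Let $Q(S,\alpha)$ be a fourfold over $\PP^2$ whose generic fibre is the Weil restriction of this conic to $\CC(\PP^2)$.
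A smooth quadric surface is the Weil restriction of its conic of lines.
So any quadric surface bundle with discriminant cover $S$ and Clifford class $\alpha$ is birational to $Q(S,\alpha)$.

The triples $(S,h,b)$ with $b\neq0$ and $b^2\equiv0\bmod4$ form a finite \'etale cover $\cM$ of the space of smooth sextic forms.
We write $\cM=\cM_0\sqcup\cM_1$ according to the parity of $b\cdot h$.
We use the following results, see \cite[Section 9]{vG} and \cite{IOOV,Laszlo,KKM}.
\begin{itemize}
\item[(V1)] A projection of a Verra fourfold $X$ with smooth discriminant gives a point $(S,h,b)$ of $\cM_0$.
Its Clifford class is $\alpha$, and $P_X(1)$ is the kernel of $b$ on $h^\perp\subset H^2(S,\ZZ)$.
A general point of $\cM_0$ arises in this way.
\item[(V2)] For general $X$, the two projections give non-isomorphic K3 surfaces.
Hence they always give distinct overlattices of $P_X(1)$.
\item[(V3)] At a very general point of $\cM_1$, the pair $(S,\alpha)$ consists of the discriminant cover and the Clifford class of a net of quadrics in $\PP^5$ with smooth base locus.
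\end{itemize}

Given $X$ and $(S,h,b)$ as in (V1), embed $P_X(1)$ primitively in the Mukai lattice $\Lambda=H^*(S,\ZZ)$ by $v\mapsto(0,v,b\cdot v/2)$.
Its orthogonal complement is spanned by $h$ and the isotropic vectors
$$e=(0,0,1),\qquad f=(2,b,b^2/4).$$
It is isometric to $U(2)\oplus\langle2\rangle$, where $U$ is the hyperbolic plane.
For $a\in\NS(S)$, we have $f\cdot a=b\cdot a$.

\begin{lem}\label{section}
If $b\cdot a$ is odd for some $a\in\NS(S)$, then $X$ is rational.
\end{lem}

\begin{proof}
We may assume that the second discriminant is smooth.
The discriminant form of $U(2)\oplus\langle2\rangle$ has exactly two non-zero isotropic elements, $e/2$ and $f/2$.
The overlattice $h^\perp$ of $P_X(1)$ corresponds to $e/2$.
By (V2), that of the second projection corresponds to $f/2$.
If the second Clifford class were non-zero, there would be a transcendental vector in $f/2+\Lambda$.
Pairing it with $a$ would show that $f\cdot a$ is even.
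So this class vanishes, and the second projection has a rational section.
\end{proof}

\begin{lem}\label{special}
Let $(S,h,b)\in\cM$ have $\alpha\neq0$, and let $\cM'\subset\cM$ be an irreducible closed subset through this point.
If the fourfold $Q$ is rational at a very general point of $\cM'$, then $Q(S,\alpha)$ is rational.
\end{lem}

\begin{proof}
Represent $\alpha$ by an \'etale $\PP^1$-bundle $\mathcal P\to S$.
An elementary transformation along a smooth curve adds the class of this curve to the class of $\mathcal P$ in $H^2(S,\ZZ/2)$.
So we may assume that this class is $b$.
Let $\mathcal A$ be the associated Azumaya algebra.
Its generic fibre is a division algebra, so $H^0(\mathcal A)=\CC$, and $H^2(\mathcal A/\mathcal O_S)=0$ by Serre duality.
Hence $\mathcal P$ deforms with $S$ over an \'etale neighbourhood of our point in $\cM$, as in \cite[Section 3]{deJong}.
Its class remains $b$.

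Let $\iota$ be the covering involution of $S$.
It lifts to the involution of $\mathcal P\times_S\iota^*\mathcal P$ that exchanges the factors.
Blowing up the fixed locus and taking the quotient gives a smooth projective family of models of $Q$.
Rationality specializes in such a family \cite{KT}.
\end{proof}

\begin{thm}\label{verra}
A smooth Verra fourfold $X$ is rational if and only if there are a projective K3 surface $\Sigma$ and a Hodge isometry $T_X\simeq T_\Sigma(-1)$.
\end{thm}

\begin{proof}
The condition is necessary by \cite{Guere}.
Assume that it holds.
We may suppose that the discriminants are smooth and that $\alpha\neq0$.
By Lemma \ref{section}, we may also suppose that $b\cdot\NS(S)\subset2\ZZ$.
The orthogonal complement of $T_X(1)$ in $\Lambda$ is then $N=\ZZ e+\ZZ f+\NS(S)$, and both $e$ and $f$ pair evenly with all of $N$.

The lattice $N$ has the same signature and discriminant form as $U\oplus\NS(\Sigma)$, so they lie in the same genus.
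Hence $N$ contains a vector whose square is divisible by $4$ and which pairs oddly with some element of $N$.
Removing its components along $e$ and $f$, we find $a_0\in\NS(S)$ with $a_0^2\equiv0\bmod4$ and $a_0\cdot\NS(S)\not\subset2\ZZ$.
Put $b'=b+a_0$.
Then $(S,h,b')$ is a point of $\cM$ with the same Brauer class $\alpha$, and $b'$ pairs oddly with some class of $\NS(S)$.
We apply Lemma \ref{special} to this point.

Suppose that $b'\cdot h$ is odd.
We take for $\cM'$ a component of $\cM_1$.
Consider a net as in (V3) and a point $o$ of its base locus.
The lines through $o$ in the quadrics of the net form a quadric surface bundle with the same discriminant cover and Clifford class.
A general line through $o$ lies on exactly one quadric of the net, so this bundle is birational to $\PP^4$, as in \cite{KS}.
Thus $Q$ is rational at a very general point of $\cM'$.

Suppose that $b'\cdot h$ is even.
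Then $\NS(S)$ has rank at least $3$.
Indeed, otherwise its form modulo $2$ would be non-degenerate of rank $2$.
As $a_0\cdot h$ is even, we would get $a_0\equiv h\bmod2$, contradicting $a_0^2\equiv0\bmod4$.
So we can choose $a\in\NS(S)$ with $b'\cdot a$ odd, such that $\ZZ h+\ZZ a$ is primitive and has arbitrarily large discriminant.
The loci where these classes remain algebraic give infinitely many irreducible hypersurfaces of $\cM_0$ through $(S,h,b')$.
One of them, say $\cM'$, meets the dense open set of points coming from Verra fourfolds.
By Lemma \ref{section}, $Q$ is rational at a general point of $\cM'$.

In both cases $Q(S,\alpha)$ is rational, and it is birational to $X$.
\end{proof}

\end{document}
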